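# Half of the Dirichlet L-functions to a cube-free modulus do not vanish at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $L(\frac12,\chi)\neq0$ for a proportion at least $\frac12-o(1)$ of the primitive characters modulo a cube-free integer $q$, and at least $\frac25-o(1)$ for arbitrary $q$. The main input is a power saving for bilinear forms in the Kloosterman sums $S(n,\bar m;q)$. For cube-free $q$ it holds for lengths up to $q^{1-\delta}$.

## 1. Introduction

Let $q\not\equiv2\pmod 4$, so that primitive characters modulo $q$ exist. For $j\in\{0,1\}$ let $\mathcal P_j$ be the set of those with $\chi(-1)=(-1)^j$. We have $|\mathcal P_j|\gg_\varepsilon q^{1-\varepsilon}$ for large $q$. Let $\kappa_j(q)$ be the proportion of $\chi\in\mathcal P_j$ with $L(\frac12,\chi)\ne0$.

The following non-vanishing proportions were known, up to $o(1)$.

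* **All moduli.** Iwaniec and Sarnak [IS] obtained $1/3$, Bui [Bu] $0.3411$, and Qin and Wu [QW] $7/19$. The best result is $3/8$, due to Durkan and Pearce-Crump [DP].
* **Prime moduli.** Khan and Ngo [KN] obtained $3/8$. The best result is $5/13$, due to Khan, Milićević and Ngo [KMN].
* **Other moduli.** In [DP], $5/13$ is extended to all $q$ with powerful part at most $q^{1/2}$. The same paper reaches $2/5$ for $q=rp^2$ with $r$ squarefree and of size about $p^4$.

The proportion $1/2$ was available under the Generalized Riemann Hypothesis [HR], or after averaging over $q$ (see [CM]).

Put $\nu(1)=\nu(2)=0$, $\nu(5)=3/2$, and $\nu(a)=\lceil a/4\rceil$ for all other $a\ge3$. Define
$$q_\flat=\prod_{p^a\|q}p^{\nu(a)},\qquad \theta(q)=1-\frac{\log q_\flat}{\log q}.$$
Since $\nu(a)\le a/3$, we always have $2/3\le\theta(q)\le1$.

**Theorem 1.** *Let $\varepsilon>0$. For all sufficiently large $q\not\equiv2\pmod4$ and $j\in\{0,1\}$,*
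$$\kappa_j(q)\ge\frac{\theta(q)}{1+\theta(q)}-\varepsilon .$$
*In particular:*

1. *$\kappa_j(q)\ge\frac25-\varepsilon$ for every such $q$;*
2. *$\kappa_j(q)\ge\frac12-\varepsilon$ if $q$ is cube-free, for example if $q$ is prime.*

The bound $\frac12-o(1)$ holds whenever the cube-full part of $q$ is $q^{o(1)}$, and hence for almost all moduli. We do not reach $1/2$ when the cube-full part is large.

Theorem 1 follows from the next estimate. Here $\tau(\chi)$ is the Gauss sum, $\sum^*$ runs over primitive characters, and $\|\cdot\|$ is the $\ell^2$ norm.

**Theorem 2.** *For every $\delta\in(0,1)$ there is $\eta>0$ with the following property. If $(\alpha_m)$ and $(\beta_n)$ are complex sequences supported on $|m|,|n|\le q^{1-\delta}/q_\flat$, then*
$$\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi \bmod q}\frac{\tau(\chi)^2}{q}\sum_{m,n}\alpha_m\beta_n\chi(m)\bar\chi(n)\ll_\delta q^{-\eta}\|\alpha\|\,\|\beta\|.$$

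For prime $q$ this says that $\sum_{m,n\le q^{1-\delta}}\alpha_m\beta_nS(n,\bar m;q)\ll q^{1-\eta}\|\alpha\|\|\beta\|$.

**Method.** The kernel in Theorem 2 depends only on $n\bar m$. Dilation by small primes therefore turns one large singular value into many. On the other hand, a high trace moment shows that there are few large singular values. That moment is an average of exponential sums in many variables, and we prove square-root cancellation for them outside a set of parameters of arbitrarily large codimension.

Playing multiplicity against a trace is an idea of Sarnak and Xue [SX], also used in [BG]. The different kernel $S(m,n;q)$ has been studied by non-abelian methods in [Sh, BP]. Our mollifier is that of Michel and VanderKam [MV].

## 2. Theorem 2 implies Theorem 1

Let $\mathbb E_\chi$ denote the average over $\mathcal P_j$. For fixed $0<\vartheta<1/2$ put
$$M(\chi)=\sum_{m\le q^\vartheta}\frac{\mu(m)\chi(m)}{\sqrt m}\Big(1-\frac{\log m}{\vartheta\log q}\Big),\qquad Z=L(\tfrac12,\chi)M(\chi).$$
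We use the moments of Iwaniec and Sarnak [IS]:
$$\mathbb E_\chi Z=1+o(1),\qquad \mathbb E_\chi|Z|^2=1+\frac1\vartheta+o(1).\tag{1}$$
They are recorded in this form in [Bu, §2.3], and for both parities in [QW, DP].

Fix a small $\delta>0$. We claim that
$$\mathbb E_\chi Z^2=1+o(1)\qquad\text{if }\ 2\vartheta\le\theta(q)-3\delta.\tag{2}$$
For any $N>0$, the functional equation gives
$$L(\tfrac12,\chi)^2=\sum_{n\ge1}\frac{d(n)\chi(n)}{\sqrt n}W\Big(\frac{nN}{q^2}\Big)+(-1)^j\frac{\tau(\chi)^2}{q}\sum_{n\ge1}\frac{d(n)\bar\chi(n)}{\sqrt n}W\Big(\frac nN\Big),$$
where
$$W(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac{j+s}2)^2}{\Gamma(\frac14+\frac j2)^2}(\pi x)^{-s}\frac{ds}s .$$
We have $W(x)=1+O(x^{1/3})$ and $W(x)\ll_A(1+x)^{-A}$. Take $N=q^{2\vartheta+\delta}$ and multiply by $M(\chi)^2$.

Up to a negligible error, the first sum becomes $\sum_{l\le q^{2-\delta/2}}c_l\chi(l)l^{-1/2}$, where $c_1=1+o(1)$ and $c_l\ll q^\varepsilon$. For $(l,q)=1$ we have
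$$\sideset{}{^*}\sum_\chi\chi(l)=\sum_{r\mid(q,l-1)}\mu(q/r)\varphi(r),$$
which is at most $(q,l-1)$ in absolute value. Detecting parity by $\frac12(1+(-1)^j\chi(-1))$, we see that the terms $l\ge2$ contribute
$$\ll q^{-1+2\varepsilon}\sum_\pm\sum_{2\le l\le q^{2-\delta/2}}\frac{(q,l\pm1)}{\sqrt l}\ll q^{-\delta/4+3\varepsilon}.$$

The second sum can be truncated at $n\le Nq^\delta\le q^{1-\delta}/q_\flat$, and $M(\chi)^2$ is shorter still. Both coefficient sequences have norm $O(q^\varepsilon)$. After detecting parity, Theorem 2 bounds this contribution by $O(q^{-\eta+3\varepsilon})$. This proves (2).

Now $(\operatorname{Re}Z)^2=\frac12(|Z|^2+\operatorname{Re}Z^2)$, so Cauchy–Schwarz, (1) and (2) give
$$\kappa_j(q)\ge\frac{(\mathbb E_\chi\operatorname{Re}Z)^2}{\mathbb E_\chi(\operatorname{Re}Z)^2}=\frac{2\vartheta}{1+2\vartheta}+o(1).$$
Choose $\vartheta\in\delta\mathbb Z$ with $\theta(q)-5\delta\le2\vartheta\le\theta(q)-3\delta$. Only finitely many $\vartheta$ occur, so the error is uniform in $q$. Taking $\delta$ small proves Theorem 1. ∎

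## 3. Reduction of Theorem 2 to local estimates

### 3.1. The trace

Let $\psi$ be a primitive additive character modulo $r$, and let $\tau_\psi(\chi)=\sum_x\chi(x)\psi(x)$. On $\ell^2((\mathbb Z/r\mathbb Z)^\times)$, let $T$ be the operator with matrix
$$T(n,m)=\frac1{\varphi(r)}\sideset{}{^*}\sum_{\chi\bmod r}\frac{\tau_\psi(\chi)^2}{r}\chi(m)\bar\chi(n).$$
It is diagonal in the basis of characters, and $\|T\|\le1$. Let $U_t$ be multiplication by $\psi(tm)$, and let $V_s=T^*U_sT$. For $k\ge2$ and $\mathbf t,\mathbf s\in\mathbb Z^k$ put
$$\mathcal S_r(\mathbf t,\mathbf s)=\operatorname{Tr}(U_{t_1}V_{s_1}\cdots U_{t_k}V_{s_k}).$$
Trivially $|\mathcal S_r|\le r$.

For $r=q$ we take $\psi(x)=e^{2\pi ix/q}$. By the Chinese remainder theorem these operators are tensor products, so
$$\mathcal S_q=\prod_{p^a\|q}\mathcal S_{p^a},$$
each factor being formed with the corresponding component of $\psi$. All local estimates below are uniform in $\psi$.

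Put $D=\prod_{p^a\|q}p^{\lfloor\nu(a)\rfloor}$ and $w=q_\flat/D=\prod_{p^5\|q}p^{1/2}$.

**Proposition 3.** *Let $0<\gamma<1$ and $H=\lceil Dq^\gamma\rceil$. Let the $t_i$ and $s_i$ be independent random integers, each taking the value $h$ with probability $(H-|h|)/H^2$ for $|h|<H$. There is $k=k(\gamma)$ such that*
$$\mathbb E\,|\mathcal S_q(\mathbf t,\mathbf s)|\ll_\gamma wq^{3\gamma}.$$

**Proof of Theorem 2.** We may assume that $q$ is large. Put
$$\gamma=\delta/7,\qquad X=q^{1-\delta}/q_\flat,\qquad R=wq^{5\gamma},\qquad Y=XR,$$
so that $Y\le q/(2H)$. We may assume $X\ge1$. Represent residues by integers in $(-q/2,q/2]$, and let $P_Y$ be the projection onto functions supported on $|m|\le Y$. We must bound $\lambda=\|P_XTP_X\|$.

Choose a unit vector $f=P_Xf$ with $\|P_XTf\|=\lambda$. For each prime $l\le R$ not dividing $q$, let $f_l(m)=f(\bar lm)$. There are $\gg R/\log q$ such primes. The vector $f_l$ is supported on integer multiples of $l$ in $[-Y,Y]$. Since $T$ commutes with dilations, $\|P_YTf_l\|\ge\lambda$.

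A non-zero integer in $[-Y,Y]$ has at most $2\log q$ prime factors. Hence, for every vector $g$,
$$\sum_l|\langle g,f_l\rangle|^2\le\sum_l\sum_{|m|\le Y,\ l\mid m}|g(m)|^2\le2(\log q)\|g\|^2 .$$
Apply this to an orthonormal eigenbasis of $A=(P_YTP_Y)^*(P_YTP_Y)$. With Jensen's inequality we get
$$2(\log q)\operatorname{Tr}A^k\ge\sum_l\langle A^kf_l,f_l\rangle\ge\sum_l\langle Af_l,f_l\rangle^k\gg\frac{R\lambda^{2k}}{\log q}.\tag{3}$$

The operator $F=\mathbb E\,U_{t_1}$ is multiplication by $|H^{-1}\sum_{h=1}^H\psi(hm)|^2$. This is non-negative, and it is at least $4/\pi^2$ for $|m|\le Y$. Thus $P_Y=CF^{1/2}=F^{1/2}C$ for a diagonal operator $C$ of norm at most $\pi/2$. Comparing Schatten $2k$-norms gives
$$\operatorname{Tr}A^k\ll_k\operatorname{Tr}(FT^*FT)^k=\mathbb E\,\mathcal S_q\ll wq^{3\gamma}.$$
With (3) this yields $\lambda^{2k}\ll q^{-\gamma}$. So we may take $\eta=\gamma/(2k)$. ∎

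### 3.2. The local estimates

Extend $t_i$ and $s_i$ to $i\in\mathbb Z$ with period $k$. Define $\sigma_i$ for $i\in\mathbb Z$ by $\sigma_0=0$ and $\sigma_{i+1}-\sigma_i=s_i$. Call an index $i$ *isolated modulo $p$* if
$$t_i\not\equiv0\pmod p\qquad\text{and}\qquad \sigma_j\not\equiv\sigma_i\pmod p\ \text{ whenever }\ 0<|j-i|<k.$$
This depends only on $i$ modulo $k$.

**Lemma 4.** *Let $p$ be odd and $a\in\{1,2\}$. If two consecutive indices are isolated modulo $p$, then $\mathcal S_{p^a}(\mathbf t,\mathbf s)\ll_k1$.*

**Lemma 5.** *There is an absolute constant $k_0$ such that the following holds for $k\ge k_0$. Let $p$ be any prime, $a\ge3$ and $c=\lfloor\nu(a)\rfloor$. Then $|\mathcal S_{p^a}|\le G_{p^a}$ for a function $G_{p^a}$ of $(\mathbf t,\mathbf s)$ modulo $p^c$ whose mean value is $O_k(a\,p^{\nu(a)-c})$.*

**Proof of Proposition 3.** Take $k\ge\max(k_0,8/\gamma^2)$. Each of the $2k$ variables lies in a given class modulo $d$ with probability at most $2/d+1/H$. This is at most $3d^{-\gamma}$ for $d\le q$, and at most $3/D$ for $d=D$.

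Call a prime $p\mid q$ *bad* if no two consecutive indices are isolated modulo $p$. In that case at least $k/2$ indices modulo $k$ are not isolated. For each such $i$, choose a linear form $t_i$ or $\sigma_j-\sigma_i$, with $0<|j-i|<k$, that vanishes at $(\mathbf t,\mathbf s)$ modulo $p$.

These forms have rank at least $k/4$ over $\mathbb F_p$. To see this, restrict them to the hyperplane $s_1+\dots+s_k=0$. There $(\sigma_i)$ is an arbitrary $k$-periodic sequence with $\sigma_0=0$. The chosen differences are the edges of a loopless graph on $\mathbb Z/k\mathbb Z$, so their rank is at least half the number of vertices they meet. The forms $t_i$ are independent of these and of each other.

So if $p$ is bad, then $(\mathbf t,\mathbf s)$ lies modulo $p$ in one of $O_k(1)$ fixed subspaces of codimension at least $k/4$. On each subspace, at least $k/4$ of the $2k$ coordinates are determined by the preceding coordinates.

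Fix a squarefree $b\mid q$, and one such subspace for each $p\mid b$. If $(\mathbf t,\mathbf s)$ lies in all of them, its $i$-th coordinate is determined by the preceding ones modulo some $b_i\mid b$, where $\prod_ib_i\ge b^{k/4}$. This event has probability at most $3^{2k}b^{-\gamma k/4}$. There are $O(q^\varepsilon)$ choices of $b$ and of the subspaces. Hence the product of the bad primes exceeds $q^\gamma$ with probability
$$\ll q^{\varepsilon-\gamma^2k/4}\ll q^{-1}.$$

On that event we use $|\mathcal S_q|\le q$. Off it, we use the trivial bound at those $p^a\|q$ with $a\le2$ for which $p$ is bad or $p=2$, and Lemmas 4 and 5 elsewhere. This gives
$$|\mathcal S_q|\ll q^{2\gamma+\varepsilon}\prod_{p^a\|q,\ a\ge3}G_{p^a}.$$
The product is periodic modulo $D$. Its expectation is therefore at most $3^{2k}$ times its mean value, which is $O(wq^\varepsilon)$. ∎

It remains to prove Lemmas 4 and 5. From now on, implied constants may depend on $k$.

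## 4. Lemma 4 for prime moduli

We may assume that the indices $1$ and $2$ are isolated. In particular $s_1\ne0$ in $\mathbb F_p$. We repeatedly use the following fact: in a product of $O(1)$ operators of norm $O(1)$, changing a factor by an operator of trace norm $O(1)$ changes the trace by $O(1)$.

Since $TT^*-I$ has rank one, $V_sV_{s'}-V_{s+s'}$ has rank at most one. We may therefore delete every index $i$ with $t_i=0$, merging $s_{i-1}$ and $s_i$. This only removes terms from the sequence $(\sigma_i)$, so $1$ and $2$ stay isolated. Thus we assume that all $t_i$ are non-zero.

We fix $\mathbf s$ and $t_3,\dots,t_k$, and let $(t_1,t_2)$ vary. We first prove the bound in mean square over every finite extension of $\mathbb F_p$. We then show that the family has no singular parameters, which turns the mean bound into a pointwise one.

### Step 1. A sum of products of Kloosterman sums

Let $\mathbb F$ be the field with $Q=p^n$ elements, and extend $\psi$ to it by the trace. Put $\operatorname{Kl}(x)=\sum_{y\in\mathbb F^\times}\psi(y+x/y)$, which is real. Define matrices indexed by $\mathbb F^\times$ by
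$$\Omega(m,y)=Q^{-1/2}\psi\Big(\frac1{my}\Big),\qquad\Theta_s(y,y')=1_{y'=y+s},\qquad V'_s=\Omega\Theta_s\Omega^*.$$
They have norm at most $1$, and
$$V'_s(m,m')=\frac1Q\sum_{y\ne0,-s}\psi\Big(\frac1{my}-\frac1{m'(y+s)}\Big)=\frac1{Q^2}\sum_{x\in\mathbb F}\psi(sx)\operatorname{Kl}\Big(\frac xm\Big)\operatorname{Kl}\Big(\frac x{m'}\Big).\tag{4}$$
The second equality follows from $\operatorname{Kl}(x/m)=\sum_{y\neq0}\psi(xy+1/(my))$ and orthogonality.

Let $\mathcal S'=\operatorname{Tr}(U_{t_1}V'_{s_1}\cdots U_{t_k}V'_{s_k})$. When $Q=p$, the matrices $T(x,m)$ and $p^{-1}\operatorname{Kl}(x/m)$ differ by the rank-one contribution of the principal character. By (4), $V_s-V_s'$ then has rank at most $3$, and so $\mathcal S_p=\mathcal S'+O(1)$.

For any $Q$ and $t\ne0$,
$$(\Omega^*U_t\Omega)(y',y)=Q^{-1}\operatorname{Kl}\big(t(1/y-1/y')\big).$$
The diagonal part of this matrix is $-Q^{-1}I$, which has trace norm less than $1$. Removing it, we find for $t_1t_2\ne0$ that $\mathcal S'=\Sigma_Q(t_1,t_2)+O(1)$, where
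$$\Sigma_Q(t_1,t_2)=Q^{-k}\sum_{y\in\mathcal X(\mathbb F)}\prod_{i\bmod k}\operatorname{Kl}(t_i\Delta_i(y)),\qquad\Delta_i(y)=\frac1{y_i}-\frac1{y_{i-1}+s_{i-1}}.$$
Here $\mathcal X\subset(\mathbb P^1)^k$ is the complement of the divisors
$$y_i=0,\qquad y_i=-s_i,\qquad y_i=\infty,\qquad y_i=y_{i-1}+s_{i-1}.\tag{5}$$
It suffices to prove that $\Sigma_p\ll1$.

### Step 2. The mean square

Write $E=V'_{s_2}U_{t_3}\cdots V'_{s_k}$, so that
$$\mathcal S'=\sum_{m,m'}\psi(t_1m+t_2m')V'_{s_1}(m,m')E(m',m).$$
Since $s_1\ne0$, Weil's bound for the first sum in (4) gives $V'_{s_1}(m,m')\ll Q^{-1/2}$. Also $\sum_{m,m'}|E(m',m)|^2\le Q$. Parseval's identity now gives
$$\sum_{t_1,t_2\in\mathbb F^\times}|\Sigma_Q(t_1,t_2)|^2\ll Q^2.\tag{6}$$

### Step 3. The family is lisse

Fix a prime $\ell\nmid2p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. The Kloosterman sheaf $\mathcal K$ on $\mathbb G_m$ is lisse of rank $2$ and pure of weight $1$, has trace function $-\operatorname{Kl}$, and is tame at $0$ [K1, Theorem 4.1.1]. Its geometric local monodromy at $\infty$ is that of
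$$[z\mapsto z^2]_*\big(\mathcal L_{\psi(2z)}\otimes\mathcal L_{\chi_2(z)}\big),$$
where $\chi_2$ is the quadratic character [KMS, Lemma 4.9].

We need two consequences. Let $\mathcal O$ be a strictly henselian local domain over $\overline{\mathbb F}_p$, with maximal ideal $\mathfrak m$.

**(K1)** *If $f\in\mathcal O$ and $u\in\mathcal O^\times$, then $f^*\mathcal K\simeq(uf)^*\mathcal K$ on $\{f\ne0\}$.*

If $f$ is a unit, both sheaves are constant. Otherwise the claim follows from tameness, because $u$ has a compatible system of roots of all orders prime to $p$.

**(K2)** *If $g=1/f\in\mathfrak m$ and $f'-f\in\mathcal O$, then $f^*\mathcal K\simeq f'^*\mathcal K$ on $\{g\ne0\}$.*

Indeed $f'=fv^2$ with $v\in1+g\mathcal O$, so $z'=vz$ identifies the covers $z^2=f$ and $z'^2=f'$. The difference $z'-z$ lies in the maximal ideal of the strictly henselian ring $\mathcal O[1/z]$, and $z'/z$ is a square there. Hence the Artin–Schreier sheaves agree, and so do the Kummer sheaves.

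Both isomorphisms come from isomorphisms of covers, so they also hold with integral and finite coefficients.

Let $\mathcal Y=\mathbb G_m^2$, with coordinates $t_1,t_2$. Let $\mathcal F$ be the sheaf $\bigotimes_i(t_i\Delta_i)^*\mathcal K$ on $\mathcal X\times\mathcal Y$, extended by zero to $(\mathbb P^1)^k\times\mathcal Y$. Let $\pi$ be the projection to $\mathcal Y$.

**Claim.** *The sheaves $\mathcal H^i=R^i\pi_*\mathcal F$ are lisse on $\mathcal Y$.*

We use two results of Deligne [D1, Th. finitude, 2.16 and Appendice, 2.4]. On a product of varieties over a field, a constructible sheaf pulled back from one factor is locally acyclic over the other. The higher direct images of a locally acyclic constructible sheaf under a proper map are lisse.

Local acyclicity can be tested on the strict localisations at closed points. So fix a closed point $(P,t^0)$ over $\overline{\mathbb F}_p$. It suffices to find an automorphism $\Phi$ of $(\mathbb P^1)^k\times\mathcal Y$ over $\mathcal Y$, fixing $(P,t^0)$, such that on the strict localisation $\Phi^*\mathcal F$ is isomorphic to the constant family with fibre $\mathcal F_{t^0}$.

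Put $\lambda_i=t_i/t_i^0$. For $3\le i\le k$ we understand $t_i^0=t_i$, so $\lambda_i=1$. Form a graph on $\mathbb Z/k\mathbb Z$ by joining $i-1$ to $i$ when $P_i=P_{i-1}+s_{i-1}$. This includes the case $P_i=P_{i-1}=\infty$. Say that a component *touches* $i$ if either

* it contains $i$, and $P_i=0$; or
* it contains $i-1$, and $P_{i-1}+s_{i-1}=0$.

The vertices of a component can be listed as at most $k$ consecutive integers $h$, along which $P_h-\sigma_h$ is constant. Touching $i$ means that this constant equals $-\sigma_i$, for the corresponding integer representative of $i$. So if a component touches two different classes modulo $k$, then $\sigma_i=\sigma_{i'}$ for representatives with $0<|i-i'|<k$. By isolation, a component that touches $1$ or $2$ touches no other class.

Define $\rho_h=\lambda_i$ if the component of $h$ touches $i\in\{1,2\}$, and $\rho_h=1$ otherwise. Then $\rho_h$ is constant on components, and equals $\lambda_i$ on every component touching $i$, for every $i$. Define $\Phi(y,t)=(y',t)$ by
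$$y'_h=P_h+\rho_h(y_h-P_h)\quad\text{if }P_h\ne\infty,\qquad y_h'=y_h\quad\text{if }P_h=\infty.$$
This map preserves each divisor in (5) that passes through $P$.

Fix $i$, and write $a=y_i$ and $b=y_{i-1}+s_{i-1}$. Let $a',b'$ be their pullbacks by $\Phi$. We compare
$$f=t_i^0\Big(\frac1a-\frac1b\Big)\qquad\text{and}\qquad f'=\Phi^*(t_i\Delta_i)=t_i^0\lambda_i\Big(\frac1{a'}-\frac1{b'}\Big).$$

* *Both $a$ and $b$ vanish at $P$.* Then $a'=\lambda_ia$ and $b'=\lambda_ib$, so $f'=f$.
* *Exactly one vanishes at $P$.* That one is multiplied by $\lambda_i$. So $1/f\in\mathfrak m$ and $f'-f$ is regular, and (K2) applies.
* *Neither vanishes at $P$.* Then $f$ and $f'$ are regular. If $a(P)\ne b(P)$, both are units. If $a(P)=b(P)\ne\infty$, then $b'-a'=\rho_i(b-a)$. If $a(P)=b(P)=\infty$, then $f'=\lambda_if$. In each case $f'/f$ is a unit, and (K1) applies.

Taking the tensor product over $i$ proves the Claim.

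### Step 4. Weights

By the trace formula, the virtual sheaf $\sum_i(-1)^i[\mathcal H^i]$ has trace function $(-Q)^k\Sigma_Q$. Write it as $\sum_he_h[\mathcal G_h]$, where the $\mathcal G_h$ are distinct irreducible lisse sheaves on $\mathcal Y/\mathbb F_p$ and the $e_h$ are non-zero integers. If this sum is empty, there is nothing to prove.

By [D2, 3.3.1 and 3.4.1], the $\mathcal H^i$ are mixed and each $\mathcal G_h$ is pure. Let $\mathsf w$ be the largest weight that occurs. Keep $p$ fixed and let $Q=p^n\to\infty$. The trace formula and Deligne's bound on weights give
$$Q^{-2-\mathsf w}\sum_{t_1,t_2\in\mathbb F^\times}|Q^k\Sigma_Q|^2=\sum_{h,h'}e_he_{h'}\operatorname{tr}\big(\mathrm{Fr}^n\mid(\mathcal G_h\otimes\mathcal G_{h'}^\vee)_{\pi_1^{\rm geom}}\big)+o(1),$$
where $h,h'$ run over the constituents of weight $\mathsf w$.

The eigenvalues on the right have modulus $1$. Since $\mathcal G_h\otimes\mathcal G_{h'}^\vee$ is semisimple, Schur's lemma shows that the eigenvalue $1$ occurs once if $h=h'$, and not at all otherwise. The right side therefore has Cesàro mean $\sum e_h^2>0$ in $n$. By (6), the left side is $O(Q^{2k-\mathsf w})$. Hence $\mathsf w\le2k$, and at every point of $\mathcal Y(\mathbb F_p)$ we have
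$$|\Sigma_p(t_1,t_2)|\le\sum_i\operatorname{rank}\mathcal H^i.$$

By proper base change and the Künneth formula, the right side is the total dimension of
$$H^*_c\big((\mathcal X\times\mathbb G_m^k)_{\overline{\mathbb F}_p},\ \mathcal L_{\psi(\sum_i(x_i+t_i\Delta_i(y)/x_i))}\big).$$
For an exponential sum on an affine variety, this dimension is bounded in terms of the number of variables, the number of equations and the degrees alone [K2, Theorem 12]. So it is $O_k(1)$. This proves Lemma 4 for $a=1$. ∎

## 5. Prime powers

### 5.1. Stationary phase

Let $a\ge2$. Imprimitive characters modulo $p^a$ have Gauss sum zero, so
$$T(n,m)=p^{-a}\sum_{y\in(\mathbb Z/p^a\mathbb Z)^\times}\psi\Big(y+\frac n{my}\Big),$$
which is real. Thus $\mathcal S_{p^a}=p^{-2ka}\sum_x\psi(\phi(x))$, where $x=(m_i,n_i,y_i,z_i)_{i\bmod k}$ runs over $4k$ units modulo $p^a$, and
$$\phi=\sum_{i\bmod k}\Big(t_im_i+s_in_i+y_i+\frac{n_i}{m_iy_i}-z_i-\frac{n_i}{m_{i+1}z_i}\Big).$$
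Invertible row operations turn the system $\nabla\phi=0$ into
$$n_i=m_iy_i^2=m_{i+1}z_i^2,\qquad t_im_i=y_i-z_{i-1},\qquad s_in_i=z_i-y_i.\tag{7}$$

Let $\mathcal C_c$ be the set of unit solutions of (7) modulo $p^c$. For $x\in\mathcal C_c$ and $0\le j\le c$, let $N_j(x)$ be the size of the kernel of the Hessian of $\phi$ at $x$ modulo $p^j$. It is non-decreasing in $j$. By Taylor expansion,
$$\text{for }c\le j\le2c,\ \text{each }x\in\mathcal C_c\text{ has either }0\text{ or }N_{j-c}(x)\text{ lifts to }\mathcal C_j.\tag{8}$$

Put $b=\lfloor a/2\rfloor$. Shifting $x$ by multiples of $p^{a-b}$ shows that only points lying over $\mathcal C_b$ contribute to $\mathcal S_{p^a}$. Hence
$$\mathcal S_{p^a}\ll|\mathcal C_b|\qquad\text{if $a$ is even or $p=2$.}\tag{9}$$

Suppose that $a$ and $p$ are odd. The points lying over $x\in\mathcal C_b$ contribute, up to a phase, $p^{-2k}$ times a quadratic Gauss sum over $\mathbb F_p^{4k}$. This sum vanishes unless $p^{-b}\nabla\phi(x)$ lies in the image of the Hessian modulo $p$, that is, unless $x$ lifts to $\mathcal C_{b+1}$. In that case its modulus is $p^{2k}N_1(x)^{1/2}$. So, by (8),
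$$|\mathcal S_{p^a}|\le\sum_{x\in\mathcal C_b,\ x\text{ lifts}}N_1(x)^{1/2}\le|\mathcal C_{b+1}|\qquad\text{if $a$ and $p$ are odd.}\tag{10}$$

### 5.2. Lemma 4 for $a=2$

By (9) and Bézout's theorem, it suffices to show that (7) has finitely many solutions in $(\overline{\mathbb F}_p^\times)^{4k}$. Again let $1$ and $2$ be isolated.

Given a solution over an algebraically closed field, choose $\omega_1$ with $\omega_1^{-2}=m_1$. For $i\in\mathbb Z$ define $\omega_{i+1}=\omega_iz_i/y_i$ and $\xi_i=y_i/\omega_i$. Then $\omega_i^{-2}=m_i$, and (7) gives
$$\omega_{i+1}-\omega_i=s_i\xi_i,\qquad\xi_i-\xi_{i-1}=t_i\omega_i^{-3},\qquad(\omega_{i+k},\xi_{i+k})=e\,(\omega_i,\xi_i)\tag{11}$$
for a fixed $e=\pm1$. Since $s_1\ne0$, the pair $(\omega_1,\omega_2)$ determines the solution.

Suppose that there are infinitely many solutions. Then $m_1$ or $m_2$ takes infinitely many values. So there is a solution over an algebraically closed extension field in which this coordinate is transcendental over $\overline{\mathbb F}_p$. Relabel its index as $0$, which is then isolated. Give the field a non-archimedean absolute value with $|\omega_0|<1$.

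We have $|\xi_0-\xi_{-1}|=|\omega_0|^{-3}>1$. The reversal
$$(\omega_i,\xi_i,t_i,s_i)\mapsto(\omega_{-i},-\xi_{-i-1},t_{-i},s_{-i-1})$$
preserves (11) and the isolation of $0$. We may therefore assume that $\Xi:=|\xi_0|\ge|\omega_0|^{-3}$.

By induction on $1\le j\le k$,
$$|\xi_{j-1}-\xi_0|\le\Xi^{-3},\qquad|\omega_j-\omega_0-\sigma_j\xi_0|\le\Xi^{-3}.$$
Indeed, for $j<k$ we have $\sigma_j\ne0$, so the second inequality gives $|\omega_j|=\Xi$, and (11) gives the next step.

Since $|\omega_k|=|\omega_0|<1$, we must have $\sigma_k=0$. Then $|\omega_k-\omega_0|\le|\omega_0|^9<|\omega_0|$, which forces $e=1$ because $p$ is odd. But now
$$|\xi_{-1}-\xi_0|=|\xi_{k-1}-\xi_0|<1,$$
a contradiction. ∎

### 5.3. Proof of Lemma 5

We first describe the kernel of the Hessian. For $x\in\mathcal C_c$ put $u_i=z_{i-1}/y_i$ and $v_i=y_i/z_i$. Write $\dot m=dm/m$, and similarly for the other variables. Linearising (7) gives
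$$\dot n_i=\dot m_i+2\dot y_i=\dot m_{i+1}+2\dot z_i,\qquad\dot y_i-\dot m_i=u_i(\dot z_{i-1}-\dot m_i),\qquad\dot z_i-\dot n_i=v_i(\dot y_i-\dot n_i).$$
Put
$$\Lambda(u)=\begin{pmatrix}1&0\\0&u\end{pmatrix},\qquad B=\begin{pmatrix}3&2\\-2&-1\end{pmatrix}\in \mathrm{SL}_2(\mathbb Z),\qquad\mathbf r_i=\begin{pmatrix}\dot m_i\\ \dot z_{i-1}-\dot m_i\end{pmatrix}.$$
The linearised equations determine $\dot y_i$ and $\dot n_i$ from $\mathbf r_i$, and otherwise say that
$$\mathbf r_{i+1}=g_i\mathbf r_i,\qquad g_i=B^{-1}\Lambda(v_i)B\,\Lambda(u_i).$$
Hence $N_j(x)$ is the number of vectors modulo $p^j$ fixed by $g_x=g_k\cdots g_1$. Note that $\det g_x=\prod u_iv_i=1$.

**Lemma 6.** *There is an absolute constant $k_0$ such that, for $k\ge k_0$, every prime power $p^c$, and every function $f\ge0$ on $\mathrm{SL}_2(\mathbb Z/p^c\mathbb Z)$,*
$$p^{-2kc}\sum_{\mathbf t,\mathbf s\bmod p^c}\ \sum_{x\in\mathcal C_c}f(g_x)\ll\frac1{|\mathrm{SL}_2(\mathbb Z/p^c\mathbb Z)|}\sum_gf(g).$$

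*Proof.* We use the smoothing of algebraic measures by convolution (compare [GH]). Let $\Gamma=\mathrm{GL}_2\times\mathrm{GL}_1$, an open subset of $\mathbb A^5$, and let
$$\Psi_k(\mathbf u,\mathbf v)=\Big(g_k\cdots g_1,\ \prod_iv_i\Big)\in\Gamma.$$
Take the $u_i,v_i$ independent and uniform in $\mathbb Z_p^\times$. We claim that for $k\ge k_0$, the law of $\Psi_k$ has density $O(1)$ with respect to Haar probability measure on $\Gamma(\mathbb Z_p)$, uniformly in $p$.

Over $\mathbb C$, the subgroups $\{(\Lambda(u),1)\}$ and $\{(B^{-1}\Lambda(v)B,v)\}$ generate $\Gamma$. Indeed, their first components have no common eigenvector, because $B^{-1}$ has no zero entry. By Lie's theorem the Lie algebra they generate is not solvable, so it contains $\mathfrak{sl}_2$. It also surjects onto the two-dimensional quotient by $\mathfrak{sl}_2$.

A group generated by finitely many connected algebraic subgroups is a finite product of them [Bo, Proposition 2.2]. So $\Psi_{k_1}$ is dominant for some absolute $k_1$. Therefore some $5\times5$ minor $J$ of its Jacobian is a non-zero polynomial with integer coefficients. Let $d\ge1$ bound its degree, and put $\epsilon_0=1/(2d)$.

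We have $\int|J|_p^{-\epsilon_0}\ll1$, uniformly in $p$. To see this, factor $J$ in one variable and apply Hölder's inequality with the bound
$$\int_{\mathbb Z_p}|u-r|_p^{-1/2}\,du\ll1\qquad(r\in\overline{\mathbb Q}_p).$$
Then repeat the argument with the leading coefficient, until a fixed non-zero integer remains.

Fix all variables except the five in the minor. By Bézout's theorem, each fibre contains $O(1)$ points with $J\ne0$. By change of variables, the density of the image is bounded by a constant times the sum of $|J|_p^{-1}$ over these points. The integral of its $(1+\epsilon_0)$-th power is thus $\ll\int|J|_p^{-\epsilon_0}$. Averaging over the other variables, we find that the law of $\Psi_{k_1}$ has $L^{1+\epsilon_0}$ norm $O(1)$.

By Young's inequality, the $(2d+1)$-fold convolution of this law has bounded density. Further convolution with probability measures preserves the bound. This proves the claim with $k_0=(2d+1)k_1$.

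By (7), the triples $(\mathbf t,\mathbf s,x)$ modulo $p^c$ with $x\in\mathcal C_c$ correspond bijectively to tuples of units $(m_1,y_1,\mathbf u,\mathbf v)$ satisfying
$$\prod_iu_iv_i=1,\qquad\Big(\prod_iv_i\Big)^2=1.$$
By the claim, the left side in the lemma is $\ll\varphi(p^c)^2$ times the mean of $f(g)1_{\det g=1}1_{v^2=1}$ over $(g,v)\in\Gamma(\mathbb Z/p^c\mathbb Z)$. The condition $\det g=1$ has probability $1/\varphi(p^c)$. The condition $v^2=1$ has probability at most $4/\varphi(p^c)$. The lemma follows. ∎

We now finish the proof of Lemma 5. The group $\mathrm{SL}_2(\mathbb Z/p^c\mathbb Z)$ has $c+1$ orbits on $(\mathbb Z/p^c\mathbb Z)^2$. By Burnside's lemma, its elements fix $c+1$ vectors on average.

Suppose that $a\ge3$ and $a\ne5$, so $c=\lceil a/4\rceil$. Then $c\le\lfloor a/2\rfloor\le\lceil a/2\rceil\le2c$, and (8)–(10) give
$$\mathcal S_{p^a}\ll\sum_{x\in\mathcal C_c}N_c(x).$$
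The right side depends only on $(\mathbf t,\mathbf s)$ modulo $p^c$. By Lemma 6, its mean is $O(c+1)$.

Suppose that $a=5$, so $b=2$ and $c=1$. Then (8)–(10) give
$$\mathcal S_{p^5}\ll\sum_{x\in\mathcal C_1}N_1(x)^{3/2}.$$
A non-identity element of $\mathrm{SL}_2(\mathbb F_p)$ fixes at most $p$ vectors. By Lemma 6, the mean of the right side is
$$\ll2p^{1/2}+\frac{p^3}{p^3-p}\ll p^{1/2}.$$
This proves Lemma 5, and completes the proofs of Theorems 1 and 2. ∎
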